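\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\mes}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\dU}{\frac{\delta U}{\delta m}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the convergence problem for Mean Field Games with controlled diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
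\maketitle

\begin{abstract}
We study closed-loop equilibria of $N$-player stochastic differential games in which the players control their volatility as well as their drift. The Nash system is then fully nonlinear and coupled through its second derivatives. For smooth uniformly elliptic Hamiltonians and smoothing monotone couplings, in any dimension and on any time horizon, we prove that this system has a unique classical solution when $N$ is large. The solution lies within $C/N$ of the solution of the master equation, and the equilibrium trajectories converge at rate $N^{-1/2}$. The proof runs Newton's method from the mean field limit, using Schauder estimates for the linearized Nash system which do not depend on $N$. We also show that the restriction to large $N$ cannot be removed, and that approximate equilibria with memory need not converge to the Mean Field Game.
\end{abstract}
\noindent
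{\bf AMS Subject Classification:} 49N80, 91A15, 35Q89, 35K55, 49M15\\
{\bf Keywords:} Mean Field Games, controlled diffusion, Nash system, convergence problem, Newton method

\section{Introduction}
A Mean Field Game (MFG) is meant to describe the Nash equilibria of a symmetric differential game with a very large number $N$ of players \cite{ll,hmc}. Proving that it does so is known as the convergence problem. The problem is most delicate for closed-loop equilibria, in which each player observes the others and reacts to them. We study it when the players control their volatility, as they do for instance in models of portfolio choice. Player $i$ moves on the unit torus $\T^d$ according to
\[
dX^i_t=b(X^i_t,\theta^i_t)\,dt+\sqrt{2a(X^i_t,\theta^i_t)}\,dB^i_t ,
\]
where the $B^i$ are independent Brownian motions, and chooses $\theta^i_t\in\Theta$ to minimize
\[
\E\Big[\int_0^T\big(\ell(X^i_t,\theta^i_t)+f[m_{\bX_t}](X^i_t)\big)dt+g[m_{\bX_T}](X^i_T)\Big],
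\qquad m_{\bx}:=\frac1N\sum_{j=1}^N\delta_{x_j}.
\]
Write $J\phi=(D\phi,D^2\phi)$, and let $J_j$ be the same operator acting on the variable $x_j$. For $q=(p,M)$ set
\[
H(x,q)=\max_{\theta\in\Theta}\big\{-b(x,\theta)\cdot p-a(x,\theta):M-\ell(x,\theta)\big\}.
\]
Markov perfect equilibria are described by the Nash system on $Q_N=[0,T]\times(\T^d)^N$,
\begin{equation}\label{Nash}
\left\{\begin{aligned}
&-\partial_tv^i+H(x_i,J_iv^i)+\sum_{j\ne i}H_q(x_j,J_jv^j)\cdot J_jv^i=f[m_\bx](x_i),\\
&v^i(T,\bx)=g[m_\bx](x_i),\qquad i=1,\dots,N.
\end{aligned}\right.
\end{equation}
Its expected limit is the MFG system
\begin{equation}\label{MFG}
\left\{\begin{aligned}
(i)\quad&-\partial_tu+H(x,Ju)=f[m(t)](x)&&\text{in }(t_0,T)\times\T^d,\\
(ii)\quad&\partial_tm+J^*\big(mH_q(x,Ju)\big)=0&&\text{in }(t_0,T)\times\T^d,\\
&m(t_0)=m_0,\quad u(T)=g[m(T)],
\end{aligned}\right.
\end{equation}
where $J^*$ is the formal adjoint of $J$.

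Much is known when only the drift is controlled. The Nash system is then semilinear, and it is solvable for every $N$ \cite{bf}. Cardaliaguet, Delarue, Lasry and Lions \cite{cdll} proved convergence at rate $1/N$ for monotone couplings by means of the master equation. Lacker \cite{lacker} identified the limits of all closed-loop approximate equilibria by compactness and Girsanov's theorem; see also \cite{llf,djete}. A third approach uses a priori estimates on the Nash system \cite{cr,jm}.

With controlled volatility, the limit problem has been studied in \cite{lacker15,cjk,ss}, and Mou, Zhang and Zhou \cite{mzz} have solved the master equation under monotonicity. Bayraktar and Horikawa \cite{bh} obtain convergence rates for open-loop equilibria. For closed-loop equilibria we know only of results on models with special structure, such as the linear-quadratic games of Huang and Yang \cite{hy}, whose Riccati systems are solved for large $N$, and the explicit portfolio games of \cite{lz}. To our knowledge, both the solvability of \eqref{Nash} and its convergence have remained open for general nonlinear data.

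There are three obstacles. First, the equation for $v^i$ contains second derivatives of all the $v^j$, and the system need not be parabolic even though $a$ is uniformly elliptic. Second, the comparison argument of \cite{cdll} controls first derivatives of the error, whereas the feedbacks now depend on second derivatives. Third, a change of volatility is a singular change of measure, so Girsanov's theorem does not apply.

Our starting point is the analysis of Newton's method for MFG systems by Camilli and Tang \cite{ct}. They use monotonicity to bound the inverse of the linearized system, and then exploit the quadratic size of the remainder by induction. They do this to approximate a solution which is known to exist. We use the same scheme to construct a solution of \eqref{Nash}. Write the equations in \eqref{Nash} as $\cF(v)=0$, let $U$ be the solution of the master equation, and consider the iteration
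\begin{equation}\label{Newton}
\cF'(v_{n-1})(v_n-v_{n-1})=-\cF(v_{n-1}),\qquad v_n(T)=v_{n-1}(T),\qquad v_0^i=\bar v^i:=U(t,x_i,m_\bx).
\end{equation}
Each step is a linear system, governed by the operator
\begin{equation}\label{Fprime}
\big(\cF'(v)z\big)^i=-\partial_tz^i+\sum_{j}H_q(x_j,J_jv^j)\cdot J_jz^i+\sum_{j\neq i}H_{qq}(x_j,J_jv^j)J_jv^i\cdot J_jz^j .
\end{equation}
We work in H\"older spaces in which derivatives are measured in the Hilbert--Schmidt norm. In these spaces $\cF(\bar v)$ is of order $1/N$ and the Lipschitz constant of $\cF'$ is of order $\sqrt N$. The main estimate of the paper is that $\cF'(\bar v)^{-1}$ is bounded independently of $N$. Hence, for large $N$, the mean field limit lies in the region of quadratic convergence. This gives existence and the rate $1/N$ together, and an energy estimate gives uniqueness among all classical solutions (Theorem \ref{main}). The horizon $T$, the dimension $d$ and the size of the couplings are arbitrary. We do not treat common noise, degenerate diffusions or local couplings.

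Section \ref{sec:prelim} contains the assumptions and the properties of the limit problem. In Section \ref{sec:newton} we solve the Nash system by Newton's method. In Section \ref{sec:game} we deduce the convergence of the equilibria and give two counterexamples. The Appendix collects the classical parabolic results that we use.

\section{Preliminaries}\label{sec:prelim}
Here we fix the assumptions and show that the solution of \eqref{MFG} depends smoothly on $m_0$.

Let $\J=\R^d\times\mathbb S^d$, where $\mathbb S^d$ is the space of symmetric matrices. For vectors, matrices and tensors, $|\cdot|$ always denotes the square root of the sum of the squared entries. For $k\in\mathbb Z$, $W^k$ is the Sobolev space $W^{k,2}(\T^d)$. The letter $s$ denotes an integer larger than $d/2+2$. The set $\mes$ of probability measures on $\T^d$ is convex and compact in $W^{-s}$, and we give it the distance of $W^{-s}$. The map $y\mapsto\delta_y\in W^{-s}$ is of class $\cC^k$ if $s>k+d/2$. For $t_0\in[0,T)$ we set
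\[
\cE^k=L^2(t_0,T;W^{k+1})\cap W^{1,2}(t_0,T;W^{k-1})\cap \cC([t_0,T];W^k),\qquad \cD^k=L^2(t_0,T;W^{k-1})\times W^k ,
\]
each with the sum of the norms. A solution is called classical if it is continuous, together with its time derivative and its space derivatives up to order two, on the closed time interval. By a solution of \eqref{MFG} we mean a classical $u$ and a distributional $m\in\cC([t_0,T];\mes)$.

The following assumptions are in force throughout.
\begin{itemize}
\item[(A1)] $\Theta$ is a compact metric space. The functions $b,a,\ell$ and their $x$-derivatives up to order two are continuous on $\T^d\times\Theta$, and $a\in\mathbb S^d$ satisfies $a\ge\nu I$ for some $\nu>0$. Moreover $H\in\cC^\infty(\T^d\times\J)$.
\item[(A2)] $f$ and $g$ map distributions on $\T^d$ to smooth functions, and are of class $\cC^\infty$ from $W^{-k}$ to $W^k$ for every $k\in\mathbb N$.
\item[(A3)] For all $m,m'\in\mes$,
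\[
\int_{\T^d}(f[m]-f[m'])\,d(m-m')\ge0,\qquad \int_{\T^d}(g[m]-g[m'])\,d(m-m')\ge0 .
\]
\end{itemize}

\begin{remark}\label{rem:H}
$H$ is convex in $q$. Since it is differentiable, every maximizer $\theta$ in its definition satisfies $(b,a)(x,\theta)=-H_q(x,q)$. In particular $H_q$ is bounded and $-H_M\ge\nu I$. For an example, let $\Theta$ be the closed unit ball of $\J$, $(b,a)=(0,I)+\theta/2$ and $\ell=-\frac12\gamma(x)\sqrt{1-|\theta|^2}$, with $\gamma$ smooth and positive. Then
\[
H(x,p,M)=-\operatorname{tr}M+\tfrac12\sqrt{\gamma(x)^2+|p|^2+|M|^2}.
\]
\end{remark}

\begin{remark}\label{rem:f}
Assumptions (A2) and (A3) hold for $f[m]=\xi*\varphi(\xi*m)$ if $\xi$ is smooth and even and $\varphi:\R\to\R$ is smooth and nondecreasing. In general they imply
\[
\langle f'[m]\rho,\rho\rangle\ge0\qquad\text{for all }m\in\mes\text{ and }\rho\in W^{-s}\text{ with }\langle\rho,1\rangle=0,
\]
and the same for $g$. If $m$ is smooth and positive and $\rho$ is smooth, this follows from (A3) with $m'=m+\epsilon\rho$. The general case follows by density.
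\end{remark}

The next statement is proved in the Appendix by the usual arguments.

\begin{proposition}\label{wellposed}
For each $t_0\in[0,T)$ and $m_0\in\mes$, system \eqref{MFG} has a unique solution. All the space derivatives of $u$ and $\partial_tu$ are continuous and bounded, and $m$ is Lipschitz in time with values in $W^{-s}$. The bounds do not depend on $(t_0,m_0)$.
\end{proposition}

We now estimate the perturbed linearized system. The lemma is the counterpart, for controlled diffusions, of the stability estimates in \cite{ct}, \cite[Lemma 5.2]{bc} and \cite[Lemma 3.3.1]{cdll}, and it rests on the same duality identity.

\begin{lemma}\label{stable}
Let $(u,m)$ be as in Proposition \ref{wellposed} and let $r\ge s+d+5$. For $(h,h_T)\in\cD^r$ and $(k,k_0)\in\cD^{-s}$, the system
\begin{equation}\label{linMFG}
\left\{\begin{aligned}
(i)\quad&-\partial_tw+H_q(x,Ju)\cdot Jw=f'[m]\rho+h,\\
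(ii)\quad&\partial_t\rho+J^*\big(\rho H_q(x,Ju)\big)+J^*\big(mH_{qq}(x,Ju)Jw\big)=k,\\
&\rho(t_0)=k_0,\quad w(T)=g'[m(T)]\rho(T)+h_T
\end{aligned}\right.
\end{equation}
has a unique solution in $\cE^r\times\cE^{-s}$. Moreover, with $C$ independent of $(t_0,m_0)$,
\[
\|w\|_{\cE^r}+\|\rho\|_{\cE^{-s}}\le CR,\qquad R:=\|(h,h_T)\|_{\cD^r}+\|(k,k_0)\|_{\cD^{-s}} .
\]
\end{lemma}
\begin{proof}
Let $(w,\rho)$ be a solution. Set $S=\|w\|_{\cE^r}+\|\rho\|_{\cE^{-s}}$ and
\[
I=\int_{t_0}^T\!\!\int_{\T^d}H_{qq}(x,Ju)Jw\cdot Jw\,dm(t)\,dt\ge0 .
\]
Integrating the derivative of $\langle w,\rho\rangle$ in time gives
\[
I+\int_{t_0}^T\langle f'[m]\rho,\rho\rangle dt+\langle g'[m(T)]\rho(T),\rho(T)\rangle
=\langle w(t_0),k_0\rangle-\langle h_T,\rho(T)\rangle+\int_{t_0}^T\big(\langle w,k\rangle-\langle h,\rho\rangle\big)dt .
\]
By $(ii)$ we have $|\langle\rho(t),1\rangle|\le CR$. Applying Remark \ref{rem:f} to $\rho-\langle\rho,1\rangle$, we see that the terms containing $f'$ and $g'$ are at least $-CRS$. Hence $I\le CRS$.

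The matrix $H_{qq}(x,Ju)$ is bounded and nonnegative, so $|H_{qq}Jw|^2\le CH_{qq}Jw\cdot Jw$. Since finite measures embed in $W^{1-s}$, the norm of $mH_{qq}Jw$ in $L^2(t_0,T;W^{1-s})$ is at most $C\sqrt I$. Proposition \ref{lions} now gives
\[
\|\rho\|_{\cE^{-s}}\le C(\sqrt I+R),\qquad \|w\|_{\cE^r}\le C(\|\rho\|_{\cE^{-s}}+R).
\]
Thus $S\le C\sqrt{RS}+CR$, and so $S\le CR$.

The same bound holds if $f'$ and $g'$ are multiplied by a parameter in $[0,1]$. When the parameter is zero the system is triangular, and Proposition \ref{lions} solves it. Existence follows by the method of continuity.
\end{proof}

Define $U(t_0,x,m_0)=u(t_0,x)$ for $t_0<T$, and $U(T,x,m)=g[m](x)$. Classical solvability of the master equation with volatility control is due to \cite{mzz}. We need higher derivatives in $m$, so we give a proof in our setting.

\begin{proposition}\label{master}
Let $r\ge s+d+5$. Near each point of $\mes$, the map $m\mapsto U(t,\cdot,m)$ extends to a $\cC^\infty$ map from an open subset of $W^{-s}$ to $W^r$. Its derivatives of each order are bounded on $[0,T]\times\mes$. The functions $U$ and
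\[
\dU(t,x,m,y):=D_mU(t,x,m)[\delta_y-m]
\]
are continuous, together with all their derivatives in $x$ and $y$. Finally, $U$ is $\cC^1$ in $t$ and
\begin{equation}\label{ME}
-\partial_tU+H(x,J_xU)+\int_{\T^d}H_q\big(y,J_xU(t,y,m)\big)\cdot J_y\dU(t,x,m,y)\,dm(y)=f[m](x).
\end{equation}
\end{proposition}
\begin{proof}
Write the two equations and the two boundary conditions in \eqref{MFG} as $\mathcal G(u,m,m_0)=0$, where
\[
\mathcal G:\cE^r\times\cE^{-s}\times W^{-s}\to\cD^r\times\cD^{-s}.
\]
The entries of $Ju$ lie in $L^2(t_0,T;W^{r-1})\cap\cC([t_0,T];W^{r-2})$. By Moser's product and composition estimates, this space is an algebra on which composition with a smooth function is a smooth map. Its elements are multipliers of $L^2(t_0,T;W^{1-s})$. Together with (A2), this shows that $\mathcal G$ is $\cC^\infty$. By Proposition \ref{wellposed} and the compactness of $\mes$, each derivative of $\mathcal G$ is bounded at the solutions of \eqref{MFG}, uniformly in $(t_0,m_0)$.

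By Lemma \ref{stable}, the derivative of $\mathcal G$ in $(u,m)$ at such a solution has a uniformly bounded inverse. The implicit function theorem gives a smooth branch $\tilde m_0\mapsto(\tilde u,\tilde m)$ of zeros of $\mathcal G$ near $m_0$. If $\tilde m_0\in\mes$, uniqueness in Proposition \ref{lions} shows that $\tilde m$ is the law of the diffusion with coefficients $-H_q(x,J\tilde u)$. Hence $(\tilde u,\tilde m)$ is then the solution of Proposition \ref{wellposed}. Differentiating the identity $\mathcal G=0$ repeatedly, we find that each derivative of the branch solves \eqref{linMFG}, with data built from derivatives of lower order. By induction, these derivatives are uniquely determined at the points of $\mes$ and are uniformly bounded there. This proves the first two assertions.

Let $(u,m)$ start from $(t,m_0)$. By uniqueness, $U(t+\epsilon,\cdot,m(t+\epsilon))=u(t+\epsilon)$. Therefore, in $W^r$,
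\begin{equation}\label{flow}
U(t+\epsilon,\cdot,m_0)-U(t,\cdot,m_0)=u(t+\epsilon)-u(t)-D_mU(t+\epsilon,\cdot,m_0)[m(t+\epsilon)-m_0]+O(\epsilon^2).
\end{equation}
In particular $U$ is Lipschitz in $t$, and hence jointly continuous. The function $\dU$ is the uniform limit of $\epsilon^{-1}\big(U(t,x,m+\epsilon(\delta_y-m))-U(t,x,m)\big)$, so it is continuous too. Since $r$ and $s$ can be arbitrarily large, all derivatives of these two functions in $x$ and $y$ are bounded. They are then continuous by interpolation. Dividing \eqref{flow} by $\epsilon$ and using \eqref{MFG}, we obtain \eqref{ME} for the right derivative in $t$. This right derivative is continuous, so $U$ is $\cC^1$ in $t$.
\end{proof}

\section{The Newton method for the Nash system with controlled diffusion}\label{sec:newton}
In this section we bound the inverse of \eqref{Fprime} uniformly in $N$, and then prove the main theorem. From now on $C$ and the constants implicit in $O(\cdot)$ depend on the data but not on $N$. Constants which may depend on $N$ are written $C_N$.

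Let $\phi$ be a function on $(\T^d)^N$ with values in a Euclidean space. We denote by $D^k\phi$ the tensor of all its derivatives of order $k$, by $D_j$ the gradient in $x_j$, and by $|\bx-\by|$ the Euclidean distance on $(\T^d)^N$. Set
\[
\|\phi\|_{\cC^k}=\sum_{l\le k}\sup|D^l\phi|,\qquad
\|\phi\|_{\cC^{1/2}}=\sup|\phi|+\sup_{\bx\ne\by}\frac{|\phi(\bx)-\phi(\by)|}{|\bx-\by|^{1/2}},\qquad
\|\phi\|_{\cC^{5/2}}=\sum_{l\le2}\|D^l\phi\|_{\cC^{1/2}} .
\]
The following facts hold with constants independent of $N$. We have $\|\phi\|_{\cC^{1/2}}\le C\|\phi\|_{\cC^1}$, and the $\cC^{1/2}$ norm is submultiplicative. If $F$ is smooth on $\T^d\times\J$, the map $q\mapsto F(x_j,q(\bx))$ is bounded and Lipschitz on bounded sets of $\J$-valued functions in $\cC^{1/2}$. Finally, $\sum_j|J_j\phi|^2\le|D\phi|^2+|D^2\phi|^2$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{sqrtN}
\Big\|\sum_{j=1}^N\eta_j\cdot J_j\phi\Big\|_{\cC^{1/2}}\le2\sqrt N\,\max_j\|\eta_j\|_{\cC^{1/2}}\,\|\phi\|_{\cC^{5/2}}
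\end{equation}
for scalar $\phi$ and $\J$-valued functions $\eta_j$. The loss is $\sqrt N$ rather than $N$, and this is the reason for our choice of norms.

We define
\begin{gather*}
c(t,x,m)=-H_q\big(x,J_xU(t,x,m)\big),\qquad K(t,x,y,m)=H_{qq}\big(y,J_xU(t,y,m)\big)J_y\dU(t,x,m,y),\\
c^j=(b^j,a^j)=c(t,x_j,m_\bx),\qquad K^{ij}=K(t,x_i,x_j,m_\bx).
\end{gather*}
We shall see that $\cF'(\bar v)$ is close to $\cL+\cK$, where
\[
\cL=-\partial_t-\sum_jc^j\cdot J_j,\qquad (\cK z)^i=\frac1N\sum_jK^{ij}\cdot J_jz^j ,
\]
and $\cL$ acts on each component. Let $Y$ be the space of continuous functions $h$ on $Q_N$ such that $\|h\|_Y=\sup_t\|h(t)\|_{\cC^{1/2}}$ is finite. Let $X$ be the space of functions $z\in\cC^{1,2}(Q_N)$ with $z(T)=0$ such that
\[
\|z\|_X=\sup_t\|z(t)\|_{\cC^{5/2}}+\|\cL z\|_Y
\]
is finite. Both are Banach spaces. On $X^N$ and $Y^N$ we take the maximum over the $N$ components, and we keep the same notation for the norms.

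\begin{lemma}\label{structure}
We have $\sup_t\|\bar v^i(t)\|_{\cC^3}\le C$ and $\|\cF(\bar v)\|_Y\le C/N$. For $k=1,2,3$ and $\eta_1,\dots,\eta_N\in\J$,
\begin{equation}\label{coeff}
\Big|\sum_jD^kc^j\cdot\eta_j\Big|^2\le C\sum_j|\eta_j|^2\qquad\text{in }Q_N .
\end{equation}
Moreover, in the norm of $Y$ and for $j\ne i$,
\begin{equation}\label{expansion}
J_i\bar v^i=J_xU(t,x_i,m_\bx)+O(N^{-1}),\qquad J_j\bar v^i=\frac1NJ_y\dU(t,x_i,m_\bx,x_j)+O(N^{-2}).
\end{equation}
\end{lemma}
\begin{proof}
Take $s$ large in Proposition \ref{master}. Let $\Phi(t,y,m)$ be $U$, $c$, or one of their space derivatives, and let $1\le k\le3$. A derivative of $m_\bx$ in one variable $x_j$ is $O(1/N)$ in $W^{-s}$, and a derivative involving two different players is zero. By the chain rule, an entry of $D^k_\bx\Phi(t,y,m_\bx)$ which involves exactly $l$ players is $O(N^{-l})$. There are $O(N^l)$ such entries, so
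\[
|D^k_\bx\Phi(t,y,m_\bx)|\le CN^{-1/2}.
\]
It follows that
\[
D^k\big[\Phi(t,x_j,m_\bx)\big]=P_j+R_j,\qquad |P_j|\le C,\quad|R_j|\le CN^{-1/2},
\]
where $P_j$ is the tensor $D_y^k\Phi$ placed in the block $(j,\dots,j)$. With $\Phi=U$ this bounds $\bar v^i$. With $\Phi=c$ it gives \eqref{coeff}, because the tensors $P_j\cdot\eta_j$ are mutually orthogonal and $N^{-1/2}\sum_j|\eta_j|\le(\sum_j|\eta_j|^2)^{1/2}$.

By the chain rule again, the remainders in \eqref{expansion} are $N^{-1}$ and $N^{-2}$ times uniformly bounded and Lipschitz functions of $(x_i,x_j,m_\bx)$. Since $\|m_\bx-m_\by\|_{W^{-s}}\le C|\bx-\by|$, such functions are bounded in $\cC^{1/2}$. They are continuous in time: indeed $\bar v^i$ is continuous and has bounded space derivatives of all orders, so these derivatives are continuous. This proves \eqref{expansion}.

Finally, we subtract equation \eqref{ME} at $(t,x_i,m_\bx)$ from $\cF(\bar v)^i$ and use \eqref{expansion}. The Hamiltonian contributes $O(N^{-1})$. Each of the $N-1$ terms of the sum contributes $O(N^{-2})$. The atom of $m_\bx$ corresponding to $j=i$ contributes $O(N^{-1})$. Hence $\|\cF(\bar v)\|_Y\le C/N$.
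\end{proof}

The next lemma is a Schauder estimate which does not depend on the number of variables. We use Bernstein's method followed by interpolation, as Lunardi \cite{lunardi} does in fixed dimension. Related estimates in infinite dimension are in \cite{cdp,pz}. In our case the uniformity comes from \eqref{coeff}.

\begin{lemma}\label{schauder}
For every $\lambda\ge0$, the operator $\cL+\lambda:X\to Y$ is bijective. Its inverse $R_\lambda$ satisfies
\[
\sup_t\|R_\lambda h(t)\|_{\cC^{5/2}}\le C\|h\|_Y,\qquad \sup_t\|R_\lambda h(t)\|_{\cC^2}\le C(1+\lambda)^{-1/4}\|h\|_Y ,
\]
with $C$ independent of $N$ and $\lambda$.
\end{lemma}
\begin{proof}
For smooth $\phi$ and $t\le\sigma$, let $z(t)=P_{t,\sigma}\phi$ solve $\cL z=0$ with $z(\sigma)=\phi$. By Proposition \ref{lions}, all the space derivatives of $z$ exist and are $\cC^1$ in time. Put $\tau=\sigma-t$.

Let $1\le k\le3$. By Leibniz's rule, $\cL D^kz$ is a sum of $2^k-1$ tensors. Up to a permutation of the indices, each has the form $\sum_jD^lc^j\cdot J_jD^{k-l}z$ with $1\le l\le k$. We apply \eqref{coeff} with $\eta_j=J_j\zeta$, for each entry $\zeta$ of $D^{k-l}z$, and sum over the entries. This gives
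\[
|\cL D^kz|\le C\sum_{l=1}^{k+1}|D^lz| .
\]
By ellipticity, $\cL|D^kz|^2\le2D^kz\cdot\cL D^kz-2\nu|D^{k+1}z|^2$. Hence, by Young's inequality, the functions $w_k=\sum_{l=0}^k|D^lz|^2$ satisfy
\[
\cL w_k\le-\nu w_{k+1}+Cw_k,\qquad k=0,1,2,3 .
\]
For $l\in\{0,1\}$ set $V=\sum_{k=l}^3(\nu\tau/3)^{k-l}w_k$. For $k>l$, the time derivative of the weight of $w_k$ is absorbed by the term $-\nu w_k$ which comes from $\cL w_{k-1}$. Thus $\cL V\le CV$, and the maximum principle gives
\begin{equation}\label{bernstein}
\|P_{t,\sigma}\phi\|_{\cC^k}\le C\tau^{-(k-l)/2}\|\phi\|_{\cC^l},\qquad l\in\{0,1\},\quad l\le k\le3 .
\end{equation}

Suppose now that $\|\phi\|_{\cC^{1/2}}\le1$, and let $\delta=\tau^{1/4}$. The function $\inf_\by\{\phi(\by)+|\bx-\by|/\delta\}$ is $\delta^{-1}$-Lipschitz and differs from $\phi$ by at most $\delta/4$. Mollifying it at a sufficiently small scale, we get a smooth $\phi_\delta$ with $|D\phi_\delta|\le\delta^{-1}$ and $|\phi-\phi_\delta|\le\delta$. We use \eqref{bernstein} with $l=0$ for $\phi-\phi_\delta$ and with $l=1$ for $\phi_\delta$. By homogeneity we obtain
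\begin{equation}\label{smoothing}
\|P_{t,\sigma}\phi\|_{\cC^k}\le C\tau^{\frac14-\frac k2}\|\phi\|_{\cC^{1/2}},\qquad k=1,2,3 .
\end{equation}

Let $h$ have continuous space derivatives of all orders. Then $z(t)=\int_t^Te^{-\lambda(\sigma-t)}P_{t,\sigma}h(\sigma)\,d\sigma$ solves $(\cL+\lambda)z=h$. By \eqref{smoothing},
\begin{align*}
\|z(t)\|_{\cC^2}&\le C\|h\|_Y\int_0^Te^{-\lambda\tau}\tau^{-3/4}d\tau\le C(1+\lambda)^{-1/4}\|h\|_Y,\\
|D^2z(t,\bx)-D^2z(t,\by)|&\le C\|h\|_Y\int_0^\infty\min\big\{\tau^{-3/4},|\bx-\by|\tau^{-5/4}\big\}d\tau\le C\|h\|_Y|\bx-\by|^{1/2}.
\end{align*}
These are the required estimates. A general $h\in Y$ is the uniform limit of its mollifications in space, whose norms in $Y$ are at most $\|h\|_Y$. The corresponding solutions converge uniformly by the maximum principle. Their space derivatives up to order two converge uniformly by interpolation, and so do their time derivatives by the equation. The limit belongs to $X$ and satisfies the same estimates. Injectivity follows from the maximum principle.
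\end{proof}

We can now show that the Newton steps are well posed. The coupling $\cK$ has the same order as $\cL$, and Lemma \ref{schauder} only shows that $\cK R_\lambda$ is bounded. The point of the proof is that its square is small.

\begin{proposition}\label{inverse}
There exist $N_1$ and $\varepsilon,\beta>0$ with the following property. If $N\ge N_1$ and $v\in\bar v+X^N$ satisfies $\|v-\bar v\|_X\le\varepsilon N^{-1/2}$, then $\cF'(v):X^N\to Y^N$ is bijective and $\|\cF'(v)^{-1}\|\le\beta$.
\end{proposition}
\begin{proof}
We first invert $\cL+\cK$. Let $\lambda\ge1$, and consider $A=\cK R_\lambda$ on $Y^N$. Since $\|K^{ij}\|_Y\le C$, Lemma \ref{schauder} gives $\|A\|\le C$. We claim that
\begin{equation}\label{square}
\|A^2\|\le C\big(\lambda^{-1/4}+N^{-1/2}\big),
\end{equation}
with $C$ independent of $\lambda$.

Let $h\in Y^N$ with $\|h\|_Y\le1$. Expand $K$ in its first space variable,
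\[
K(t,x,y,m)=\sum_{\omega\in\mathbb Z^d}e_\omega(x)K_\omega(t,y,m),\qquad e_\omega(x)=e^{2\pi\mathrm i\,\omega\cdot x}.
\]
Every $x$-derivative of $K$ is bounded and Lipschitz in $(y,m)$. Therefore
\[
(Ah)^j=\sum_\omega e_\omega(x_j)S_\omega,\qquad S_\omega=\frac1N\sum_lK_\omega(t,x_l,m_\bx)\cdot J_lR_\lambda h^l,\qquad\|S_\omega\|_Y\le C(1+|\omega|)^{-d-4}.
\]
Note that $S_\omega$ does not depend on $j$. Set $Z_\omega=R_\lambda S_\omega$ and
\[
\Gamma_{\omega,j}=J_j\big(e_\omega(x_j)Z_\omega\big)-e_\omega(x_j)J_jZ_\omega .
\]
This commutator involves only $Z_\omega$ and $D_jZ_\omega$. By the second estimate of Lemma \ref{schauder},
\[
\|\Gamma_{\omega,j}\|_Y\le C(1+|\omega|)^3\lambda^{-1/4}\|S_\omega\|_Y .
\]
Since $(\cL+\lambda)\big(e_\omega(x_j)Z_\omega\big)=e_\omega(x_j)S_\omega-c^j\cdot\Gamma_{\omega,j}$, we have
\[
J_jR_\lambda\big(e_\omega(x_j)S_\omega\big)=e_\omega(x_j)J_jZ_\omega+\Gamma_{\omega,j}+J_jR_\lambda\big(c^j\cdot\Gamma_{\omega,j}\big).
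\]
We multiply by $K^{ij}/N$ and sum over $j$. The last two terms contribute at most $C\max_j\|\Gamma_{\omega,j}\|_Y$. In the first term all the operators $J_j$ act on the same function $Z_\omega$, so \eqref{sqrtN} applies:
\[
\Big\|\frac1N\sum_je_\omega(x_j)K^{ij}\cdot J_jZ_\omega\Big\|_Y\le C(1+|\omega|)N^{-1/2}\|S_\omega\|_Y .
\]
Summing over $\omega$ proves \eqref{square}.

Fix $\lambda$, independent of $N$, such that $\|A^2\|\le1/2$ for all large $N$. Then $I+A$ has the inverse $(I-A)(I-A^2)^{-1}$, whose norm is at most $C$. The substitution $z=e^{\lambda(T-t)}R_\lambda k$ turns the equation $(\cL+\cK)z=h$ into $(I+A)k=e^{-\lambda(T-t)}h$. So there is a unique solution $z\in X^N$, and $\sup_t\|z^i(t)\|_{\cC^{5/2}}\le C\|h\|_Y$. Since $\cL z=h-\cK z$, we conclude that $\|(\cL+\cK)^{-1}\|\le C$.

We now compare $\cF'(v)$ with $\cL+\cK$. By \eqref{Fprime},
\begin{equation}\label{difference}
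\big((\cF'(v)-\cL-\cK)z\big)^i=\sum_j\mu_j(v)\cdot J_jz^i+\sum_j\mu_{ij}(v)\cdot J_jz^j ,
\end{equation}
where
\[
\mu_j(v)=H_q(x_j,J_jv^j)+c^j,\qquad \mu_{ij}(v)=\mathbf 1_{\{j\ne i\}}H_{qq}(x_j,J_jv^j)J_jv^i-\frac1NK^{ij}.
\]
By \eqref{expansion}, in the norm of $Y$, $\mu_j(\bar v)$ and $\mu_{ii}(\bar v)$ are $O(N^{-1})$, and $\mu_{ij}(\bar v)=O(N^{-2})$ for $j\ne i$. Using \eqref{sqrtN} for the first sum in \eqref{difference}, we get
\begin{equation}\label{close}
\|\cF'(\bar v)-\cL-\cK\|\le CN^{-1/2}.
\end{equation}
Next let $\|v-\bar v\|_X\le1$ and $\|w-\bar v\|_X\le1$. Then
\begin{align*}
\big((\cF'(v)-\cF'(w))z\big)^i={}&\sum_j\big(H_q(x_j,J_jv^j)-H_q(x_j,J_jw^j)\big)\cdot J_jz^i
+\sum_{j\ne i}H_{qq}(x_j,J_jv^j)J_jz^j\cdot J_j(v^i-w^i)\\
&+\sum_{j\ne i}\big(H_{qq}(x_j,J_jv^j)-H_{qq}(x_j,J_jw^j)\big)J_jz^j\cdot J_jw^i .
\end{align*}
The components of $v$ and $w$ are bounded in $\cC^{5/2}$ by Lemma \ref{structure}. Applying \eqref{sqrtN} to each of the three sums gives
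\begin{equation}\label{lipschitz}
\|\cF'(v)-\cF'(w)\|\le C\sqrt N\,\|v-w\|_X .
\end{equation}
By \eqref{close} and \eqref{lipschitz}, for $v$ as in the statement we have $\|\cF'(v)-\cL-\cK\|\le C(N^{-1/2}+\varepsilon)$. For small $\varepsilon$ and large $N$, the conclusion follows by a Neumann series.
\end{proof}

We come to the main result.

\begin{theorem}\label{main}
Assume (A1), (A2) and (A3). There exist $N_0$ and $C$, depending only on the data, such that for every $N\ge N_0$ the Nash system \eqref{Nash} has a unique classical solution $v$. With $\bar v^i(t,\bx)=U(t,x_i,m_\bx)$, it satisfies
\begin{equation}\label{rate}
\max_i\sup_{t\in[0,T]}\|v^i(t)-\bar v^i(t)\|_{\cC^{5/2}}\le\frac CN .
\end{equation}
Moreover, the Newton iterates \eqref{Newton} are well defined and
\begin{equation}\label{quadratic}
\|v_n-v\|_X\le\frac1{\sqrt N}\Big(\frac C{\sqrt N}\Big)^{2^n},\qquad n\ge0 .
\end{equation}
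\end{theorem}
\begin{proof}
\emph{Existence.} We may assume $\varepsilon\le1$. Let $\mathcal B$ be the closed ball of radius $\varepsilon N^{-1/2}$ around $\bar v$ in $\bar v+X^N$. Suppose that $v_0,\dots,v_n\in\mathcal B$. Then $v_{n+1}$ is well defined by Proposition \ref{inverse}, and $\delta_k=\|v_{k+1}-v_k\|_X$ satisfies $\delta_k\le\beta\|\cF(v_k)\|_Y$ for $k\le n$. By Lemma \ref{structure}, $\delta_0\le C_0/N$. For $1\le k\le n$, \eqref{Newton} gives
\[
\cF(v_k)=\int_0^1\big(\cF'(v_{k-1}+\sigma(v_k-v_{k-1}))-\cF'(v_{k-1})\big)(v_k-v_{k-1})\,d\sigma .
\]
By \eqref{lipschitz}, there is a constant $\kappa\ge2$, independent of $N$ and $n$, such that
\begin{equation}\label{step}
\delta_k\le\beta\|\cF(v_k)\|_Y\le\kappa\sqrt N\,\delta_{k-1}^2 .
\end{equation}
Set $\vartheta=\kappa C_0N^{-1/2}$. Take $N$ so large that $\vartheta\le1/2$ and $2C_0/N\le\varepsilon N^{-1/2}$. Then \eqref{step} gives $\kappa\sqrt N\delta_k\le\vartheta^{2^k}$ for $k\le n$, and hence
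\[
\|v_{n+1}-\bar v\|_X\le\sum_{k\le n}\delta_k\le\frac{2\vartheta}{\kappa\sqrt N}=\frac{2C_0}N .
\]
Thus $v_{n+1}\in\mathcal B$, and the induction continues. The sequence converges in $\bar v+X^N$ to some $v$, with
\[
\|v_n-v\|_X\le\sum_{k\ge n}\delta_k\le N^{-1/2}\vartheta^{2^n}.
\]
By \eqref{step}, $\cF(v)=0$. Since $v(T)=\bar v(T)$, the terminal condition holds as well. This proves \eqref{quadratic}, and the case $n=0$ gives \eqref{rate}.

\emph{Uniqueness.} Let $w$ be any classical solution, not assumed to be close to $\bar v$. Put $z=w-v$ and
\[
\Xi^2=\sum_i\big(|Dz^i|^2+|D^2z^i|^2\big).
\]
Let $t_*$ be the smallest time such that $z=0$ on $[t_*,T]$, and suppose that $t_*>0$. By Taylor's formula, $|\cF'(v)z|$ is bounded by a constant, depending on $N$ and $w$, times $\Xi^2$. By \eqref{expansion} and \eqref{rate},
\[
|\mu_j(v)|\le\frac CN,\qquad\sum_j|\mu_{ij}(v)|^2\le C\sum_j|J_j(v^i-\bar v^i)|^2+\frac C{N^2}\le\frac C{N^2}.
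\]
So the right-hand side of \eqref{difference} is bounded by $CN^{-1/2}(|Dz^i|+|D^2z^i|)+CN^{-1}\Xi$. Since $\Xi\to0$ uniformly as $t\to t_*$, there is $t_1<t_*$ such that
\begin{equation}\label{smallrhs}
\sum_i\big|\cL z^i+(\cK z)^i\big|^2\le\frac CN\,\Xi^2\qquad\text{for }t\in[t_1,t_*].
\end{equation}

Let $\Delta$ be the Laplacian in all the $Nd$ variables, so that $\|\Delta\psi\|_{L^2}=\|D^2\psi\|_{L^2}$. For a smooth $\mathbb S^d$-valued function $B$, two integrations by parts give
\begin{equation}\label{parts}
\Big|\int(B:D_j^2\phi)\,\Delta\psi-\sum_{l=1}^{Nd}\int B\,D_j\partial_l\phi\cdot D_j\partial_l\psi\Big|\le C_N\|DB\|_{L^\infty}\|D\phi\|_{L^2}\|D^2\psi\|_{L^2}.
\end{equation}
By density this holds for all $\phi,\psi\in\cC^2$. Set $E_k(t)=\sum_i\|D^kz^i(t)\|_{L^2}^2$ for $k=1,2$. We multiply $\cL z^i+(\cK z)^i$ by $-\Delta z^i$, integrate in space and sum over $i$. The time derivative gives $-\frac12E_1'$. The first order terms, and the errors in \eqref{parts}, are at most $C_N\sqrt{E_1E_2}$. Up to these errors, the second order part of $\cL$ gives at least $\nu E_2$, while the second order part of $\cK$ is bounded in absolute value by
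\[
\frac CN\int\sum_{i,j}|D_jDz^j|\,|D_jDz^i|\le\frac CN\int\Big(\sum_j|D^2z^j|^2\Big)^{1/2}\sum_i|D^2z^i|\le\frac C{\sqrt N}E_2 .
\]
Together with \eqref{smallrhs}, this yields
\[
-\tfrac12E_1'+\big(\nu-CN^{-1/2}\big)E_2\le C_N\sqrt{E_1E_2}\qquad\text{on }[t_1,t_*].
\]
Here $C$ does not depend on $w$, so we can choose $N_0$ such that $CN^{-1/2}\le\nu/2$. Then $-E_1'\le C_NE_1$. Since $E_1(t_*)=0$, we get $Dz=0$ on $[t_1,t_*]$. Now \eqref{smallrhs} gives $\partial_tz=0$ there, and hence $z=0$. This contradicts the definition of $t_*$.
\end{proof}

\begin{remark}
The rate in \eqref{rate} is optimal. Take $d=1$, no control, $(b,a)=(0,1)$, $\ell=f=0$ and $g[m]=\langle m,\cos2\pi\cdot\rangle^2$. Then $v^i(0,\bx)-\bar v^i(0,\bx)$ is the variance of $\frac1N\sum_j\cos2\pi X_T^j$, which is of exact order $1/N$.
\end{remark}

\begin{remark}
In this section (A3) was used only through Proposition \ref{master}. Theorem \ref{main} therefore holds without monotonicity whenever \eqref{ME}, with terminal value $g$, has a solution with the regularity stated there.
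\end{remark}

\section{Convergence of the equilibria and two counterexamples}\label{sec:game}
We return to the game. Let $N\ge N_0$, let $\hat\theta(x,q)$ be a Borel selection of maximizers in the definition of $H$, and consider the feedbacks
\begin{equation}\label{feedback}
\theta^i(t,\bx)=\hat\theta\big(x_i,J_iv^i(t,\bx)\big).
\end{equation}
By Remark \ref{rem:H}, the coefficients of player $i$ are then $-H_q(x_i,J_iv^i)$. They are continuous and uniformly elliptic, so the state equation has a weak solution $\bX$, unique in law \cite{sv}. We lift the trajectories to $\R^d$.

\begin{theorem}\label{chaos}
The feedbacks \eqref{feedback} form a Nash equilibrium from every initial time and position, with values $v^i$. Suppose that the $X_0^i$ are independent with law $m_0\in\mes$, and let $(u,m)$ solve \eqref{MFG} with $t_0=0$. Let $\bar X^i$ be the diffusion with coefficients $-H_q(x,Ju)$, driven by $B^i$ and started at $X_0^i$. Then, for every $i$,
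\[
\E\sup_{t\le T}|X^i_t-\bar X^i_t|^2+\sup_{t\le T}\E\|m_{\bX_t}-m(t)\|_{W^{-s}}^2+\E|v^i(0,\bX_0)-u(0,X_0^i)|^2\le\frac CN .
\]
\end{theorem}
\begin{proof}
Suppose that player $i$ uses a progressively measurable control $\theta_t$ while the others use \eqref{feedback}. By It\^o's formula and \eqref{Nash}, the drift of $v^i(t,\bX_t)$ is
\[
H(X_t^i,J_iv^i)+(b,a)(X_t^i,\theta_t)\cdot J_iv^i-f[m_{\bX_t}](X^i_t)\ge-\ell(X_t^i,\theta_t)-f[m_{\bX_t}](X^i_t),
\]
with equality for \eqref{feedback}. This proves the first assertion.

The processes $\bar X^i$ are strong solutions of an equation with Lipschitz coefficients $c(t,x,m(t))$. They are therefore independent, with law $m(t)$ at time $t$. Since $W^{-s}$ is a Hilbert space, $\E\|m_{\bar\bX_t}-m(t)\|^2_{W^{-s}}\le C/N$. Setting $e(t)=\max_i\E\sup_{\sigma\le t}|X^i_\sigma-\bar X^i_\sigma|^2$, we obtain
\[
\E\|m_{\bX_t}-m(t)\|_{W^{-s}}^2\le Ce(t)+C/N .
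\]
By \eqref{rate} and \eqref{expansion}, the coefficients of $X^i$ and $\bar X^i$ differ by at most
\[
C\big(N^{-1}+|X_t^i-\bar X_t^i|+\|m_{\bX_t}-m(t)\|_{W^{-s}}\big).
\]
The matrix square root is Lipschitz on $\{a\ge\nu I\}$. Doob's inequality thus gives $e(t)\le C/N+C\int_0^te(\sigma)\,d\sigma$, and so $e(T)\le C/N$. This bounds the first two terms. The bound on the third follows from \eqref{rate}, because $u(0,x)=U(0,x,m_0)$ and $U$ is Lipschitz in $m$.
\end{proof}

When only the drift is controlled, the Nash system is well posed for every $N$. This is no longer true here, so $N_0$ must depend on the data. The mechanism of the example is that of Kichenassamy's nonexistence result for the Perona--Malik equation \cite{kich}.

\begin{proposition}\label{smallN}
For every $N\ge2$ there are data satisfying (A1)--(A3), with $d=1$, such that for no $T>0$ does the $N$-player system \eqref{Nash} have a unique classical solution.
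\end{proposition}
\begin{proof}
Let $H$ depend only on $M\in\R$, with
\[
H(M)=M+2(N-1)M^{-1/(N-1)}\qquad\text{near }M=1 .
\]
Then $H'(1)=-1$ and $H''(1)>0$. Extend $H$ to a smooth convex function with $-2\le H'\le-1/2$ which is affine near $\pm\infty$. By Legendre duality, (A1) holds with $b=0$ and $a=\theta$, where $\Theta$ is the range of $-H'$. Near $M=1$,
\begin{equation}\label{wrongsign}
H(M)+(N-1)MH'(M)=NM .
\end{equation}

Choose $k\in\cC^\infty(\T)$ with $k''(0)=1$ which is not analytic at $0$. Choose $\chi\in\cC^\infty(\mathbb C;\R)$ with $\chi(e^{2\pi\mathrm iy})=k(y)$. The product $\prod_je^{2\pi\mathrm ix_j}$ is a polynomial in the power sums $\sum_je^{2\pi\mathrm ilx_j}$, $1\le l\le N$. It therefore equals $P(m_\bx)$, where $P$ is a polynomial in finitely many Fourier coefficients. Take $f=0$ and $g[m]=\chi(P(m))$. Then (A2) holds, (A3) holds because $g[m]$ is constant in $x$, and $g[m_\bx]=k(x_1+\dots+x_N)$.

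The system is invariant under permutations of the players, and under the translations of $\T^N$ which preserve $x_1+\dots+x_N$. A unique solution would thus have the form $v^i=\phi(t,x_1+\dots+x_N)$, with
\[
-\partial_t\phi+H(\phi'')+(N-1)H'(\phi'')\phi''=0,\qquad\phi(T)=k .
\]
By \eqref{wrongsign} and the continuity of $\phi''$, we would have $\partial_t\phi=N\phi''$ on $(T-\epsilon,T]\times(-\epsilon,\epsilon)$ for some $\epsilon>0$. This is the forward heat equation. By its interior estimates $\phi(T)=k$ would be analytic at $0$, a contradiction.
\end{proof}

The theorem of \cite{lacker} covers approximate equilibria whose strategies depend on the past trajectories. It has no analogue here, because volatilities can be read from the trajectories. The example uses punishment strategies, as in the folk theorems of \cite{bcr,cardrainer}.

\begin{proposition}\label{folk}
For every $T>0$ there are data satisfying (A1)--(A3), and path-dependent $CN^{-1/2}$-Nash equilibria, whose empirical measures converge to a flow different from the solution of \eqref{MFG}.
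\end{proposition}
\begin{proof}
Take $d=1$, $m_0=\delta_0$, $\Theta=[1,3]$, $b=0$, $a=\theta$, and
\[
\ell(\theta)=1-\sqrt{(3-\theta)(\theta-1)},\qquad f=0,\qquad g[m]=e^{12\pi^2T}\langle m,\cos2\pi\cdot\rangle .
\]
Then $H=\sqrt{1+M^2}-2M-1$, and (A1)--(A3) hold. In the solution of \eqref{MFG}, $u$ is constant in $x$ and the agents use $\theta=2$.

In the $N$-player game, let $\tau$ be the first time at which some quadratic variation satisfies $6t-\langle X^j\rangle_t\ge1/N$, with $\tau=T$ if this does not happen. Let every player use $\theta=3$ before $\tau$ and $\theta=1$ afterwards. If nobody deviates, then $\tau=T$, each player has expected cost $T+1$, and the empirical measures converge to the heat flow with diffusivity $3$.

Suppose that player $i$ alone deviates to a control $\theta_t$. Then $\int_0^\tau2(3-\theta_t)dt\le1/N$. Since $\ell\ge0$ and $\ell(\theta)\ge1-\sqrt{2(3-\theta)}$, the running cost is at least $\tau-\sqrt{T/N}$. For $j\ne i$ we have $X^j_\tau=\sqrt6B^j_\tau$ and
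\[
\E\cos2\pi X^j_T=\E\big[e^{-4\pi^2(T-\tau)}\cos2\pi X^j_\tau\big].
\]
The processes $e^{12\pi^2t}\cos(2\pi\sqrt6B^j_t)$ are independent bounded martingales with mean one. By Doob's inequality, $\frac1N\sum_{j\ne i}\cos2\pi X^j_\tau=e^{-12\pi^2\tau}+O(N^{-1/2})$ in $L^2$. The expected cost of player $i$ is therefore at least
\[
\E\big[\tau+e^{8\pi^2(T-\tau)}\big]-CN^{-1/2}\ge T+1-CN^{-1/2}.\qedhere
\]
\end{proof}

\appendix
\section{Appendix: classical results on parabolic equations}
The first statement is the Evans--Krylov theorem for the Cauchy problem for Bellman equations \cite[Section 6.4]{krylov}. The bounds on higher derivatives follow from it by difference quotients and the linear Schauder estimates \cite[Chapter IV]{lsu}.

\begin{proposition}\label{krylov}
Assume (A1). Let $\psi\in\cC^\infty(\T^d)$, and let $\phi$ and all its space derivatives be bounded and Lipschitz on $[t_0,T]\times\T^d$. Then the problem
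\[
-\partial_tu+H(x,Ju)=\phi,\qquad u(T)=\psi
\]
has a unique classical solution. Each space derivative of $u$ and of $\partial_tu$ is continuous. It is bounded in terms of $T$, the data in (A1) and the bounds on $\phi$ and $\psi$.
\end{proposition}

The second statement is J.-L.~Lions' theorem \cite[Chapter 3]{lm} for the triple $W^{k+1}\subset W^k\subset W^{k-1}$. The required coercivity is G\aa rding's inequality. The result holds on a torus of any dimension.

\begin{proposition}\label{lions}
Let $k\in\mathbb Z$. Let $c=(b,a)$ be a function of $(t,x)$ which is continuous together with its space derivatives up to order $|k|+2$, with $a\ge\nu I$. Then the maps
\[
w\mapsto\big(-\partial_tw-c\cdot Jw,\ w(T)\big),\qquad\rho\mapsto\big(\partial_t\rho-J^*(\rho c),\ \rho(t_0)\big)
\]
are isomorphisms from $\cE^k$ onto $\cD^k$. The norms of their inverses depend only on $k$, $\nu$, $T$, the dimension and the bounds on $c$.
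\end{proposition}

\begin{proof}[Proof of Proposition \ref{wellposed}]
Since $H_q$ is bounded and $W^s\subset\cC^2(\T^d)$, every $\mes$-valued solution of \eqref{MFG}$(ii)$ is Lipschitz in time with values in $W^{-s}$, with a constant $L$ independent of $u$. Let $\mathcal M$ be the set of $L$-Lipschitz curves from $[t_0,T]$ to $\mes$. It is convex and compact in $\cC([t_0,T];W^{-s})$.

For $\mu\in\mathcal M$, let $u$ be given by Proposition \ref{krylov} with $\phi=f[\mu(t)]$ and $\psi=g[\mu(T)]$. By (A2) and the compactness of $\mes$, the bounds on $u$ do not depend on $\mu$ or $t_0$. Let $\Psi(\mu)\in\mathcal M$ be the flow of laws of the diffusion with coefficients $-H_q(x,Ju)$ and initial law $m_0$. If $\mu_n\to\mu$, then $u_n\to u$ uniformly by the comparison principle, and all space derivatives converge by interpolation. Hence $\Psi$ is continuous. Schauder's fixed point theorem gives a solution with the stated bounds.

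For uniqueness we use the argument of Lasry and Lions \cite{ll}. Let $(u_1,m_1)$ and $(u_2,m_2)$ be two solutions. Both $m_1$ and $m_2$ lie in $\mathcal M$, so $u_1$ and $u_2$ are smooth in space. Set
\[
B(x,q,q')=H(x,q')-H(x,q)-H_q(x,q)\cdot(q'-q)\ge0 .
\]
Integrating the derivative of $\langle u_1-u_2,m_1-m_2\rangle$ and using (A3), we obtain
\[
\int_{t_0}^T\!\!\int_{\T^d}B(x,Ju_1,Ju_2)\,dm_1\,dt+\int_{t_0}^T\!\!\int_{\T^d}B(x,Ju_2,Ju_1)\,dm_2\,dt\le0 .
\]
If $B(x,q,q')=0$, then $q'$ minimizes $B(x,q,\cdot)$, and so $H_q(x,q')=H_q(x,q)$. It follows that $m_1$ solves the same linear equation as $m_2$. Proposition \ref{lions} gives $m_1=m_2$, and then $u_1=u_2$.
\end{proof}

\end{document}
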